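\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\Hg}{\mathcal H}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\title{Explicit Optimal Expanders Can Have Nearly Optimal Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
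\maketitle

\begin{abstract}
A $d$-regular graph on $n$ vertices has diameter at least $\log_{d-1}n-O(1)$, and for Ramanujan graphs the spectral method gives an upper bound twice as large. We show that an explicit family of Ramanujan graphs nearly meets the lower bound. For every odd prime power $q$, the quotients of Morgenstern's graphs that live on the projective line over $\F_q[s]/(s^e)$ have degree $d=q+1$ and diameter $(1+O(1/\log d))\log_{d-1}n+O(1)$, with absolute implied constants. Their size is therefore within a power $1-O(1/\log d)$ of the Moore Bound as $n\to\infty$. We prove more: for large $q$, once the length passes this threshold, the non-backtracking walks are shared almost equally among \emph{all} pairs of endpoints. The proof counts walks as points of an algebraic variety, and shows that the large cohomology groups of this variety do not depend on the endpoints.
\end{abstract}

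\section{Introduction}

A network of given degree can be optimized for its diameter or for its expansion. Dinitz, Schapira and Shahaf~\cite{DSS} showed that the two goals are related: a graph whose size is close to the Moore Bound must be a good expander. Their argument gives optimal expansion, up to a constant, only for graphs within an additive $O(d^{k/2})$ of the Moore Bound, and no such graphs of large diameter $k$ are known. In the other direction, the best spectral expanders, the Ramanujan graphs, are only guaranteed to have about the \emph{square root} of the number of vertices that their diameter allows.

It is thus natural to ask for one explicit family that is essentially best possible in both respects. We show that there is such a family when the degree is a large constant.

\subsection{The Diameter of Ramanujan Graphs}

Lubotzky, Phillips and Sarnak (LPS)~\cite{LPS} proved that a $d$-regular Ramanujan graph has diameter at most $2\log_{d-1}n+O(1)$. Sarnak~\cite[Chapter 3]{Sarnak} suggested that the factor $2$ could be replaced by $1+\varepsilon$. This holds for almost all pairs of vertices~\cite{LP,Sardari}. It fails for the diameter of the classical Cayley graphs: infinitely many LPS graphs~\cite{Sardari} and Morgenstern graphs~\cite{SZ} have diameter at least $\frac43\log_{d-1}n-O(1)$. Sardari and Zargar~\cite{SZ} derived a matching upper bound for Morgenstern's graphs from a twisted Linnik--Selberg conjecture.

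The obstruction behind $\frac43$ is not visible in the quotients of these graphs on the projective line. For the LPS graphs, experiments of Rivin and Sardari~\cite{RS} indicate that those quotients have optimal diameter. To our knowledge, no explicit Ramanujan family of bounded degree has been proved to have a factor below $\frac43$.

Outside this setting more is known. Random regular graphs have diameter $\log_{d-1}n+O(\log\log n)$~\cite{BF} and are Ramanujan with positive probability~\cite{HMY}, but they are not explicit. For fixed diameter and growing degree, Cames van Batenburg and Korsky~\cite{CK} recently attained the Moore Bound asymptotically.

\subsection{Our Results}

Let $q$ be an odd prime power, $\nu\in\F_q$ a non-square, and $R=\F_q[s]/(s^e)$. The graph $G_{q,e}$ has vertex set $\mathbb P^1(R)$, of size $n=(q+1)q^{e-1}$. It joins each vertex to its images under the $q+1$ matrices
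\begin{equation}\label{eq:gens}
\begin{pmatrix}1&0\\0&1\end{pmatrix}+\sqrt{1+s}\begin{pmatrix}b&-\nu c\\c&-b\end{pmatrix},\qquad b,c\in\F_q,\quad b^2-\nu c^2=-1 .
\end{equation}
Loops and parallel edges are allowed. The graph is a quotient of one of Morgenstern's~\cite{Mor}, and is known to be a non-bipartite Ramanujan graph. Towers of this kind are studied in~\cite{BGV}.

\begin{theorem}\label{thm:main}
For every odd prime power $q$ and every $e\ge1$,
\[
e\le\diam(G_{q,e})\le\Bigl(1+\frac{216}{\log_2q}\Bigr)e+147 .
\]
In particular, if $k$ is the diameter, then the Moore Bound satisfies $\mu_{q+1,k}\le q^{148}\,n^{1+216/\log_2q}$.
\end{theorem}

Table~\ref{tab} compares this with the bounds above. The theorem follows from a sharper statement, Theorem~\ref{thm:count}, which estimates the number of walks between any two vertices.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
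\textbf{Ramanujan graphs} & \textbf{Explicit} & \textbf{$\diam/\log_{d-1}n$ as $n\to\infty$}\\ \hline
Arbitrary~\cite{LPS} & -- & $\le2$\\ \hline
Subfamilies of LPS and Morgenstern graphs~\cite{Sardari,SZ} & yes & $\ge4/3$\\ \hline
Random~\cite{BF,HMY} & no & $1$\\ \hline
$G_{q,e}$ (Theorem~\ref{thm:main}) & yes & $\le1+216/\log_2q$\\ \hline
\end{tabular}
\caption{Diameters of Optimal Expanders.}\label{tab}
\end{table}

\noindent{\bf Our technique.} Walks of length $k$ between two vertices are the rational points of an affine variety of expected dimension $k-e$. By Deligne's theorem, only cohomology of high degree can make the count far from its average. We show that this cohomology does not change when the endpoints move. The difficulty is at infinity, where the variety is very singular. We do not analyze these singularities. Instead we carry them along, using changes of basis and a change of the variable $t=s+2$ that have poles at one auxiliary point. Duality shows that this succeeds unless a pair of small trace-zero matrices obstructs it, and we prove that such points are rare.

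Several ingredients come from earlier work. Comparing fibers through vanishing cycles is the method of Katz's appendix to~\cite{Hooley}. Sawin~\cite{Sawin1} combined it with Betti number bounds to work over a fixed large field, and used a logarithmic derivative to bound a singular locus, as we do. The trace-zero matrices are Higgs fields, and Claim~\ref{cl:perfect}(c) says that the vertices are very stable in the sense of Drinfeld and Laumon~\cite{Laumon}; nilpotent Higgs fields also govern the sup-norm bounds of~\cite{Sawin2}. Deforming a bundle or a curve by regluing at a point is standard~\cite{BL,BS}.

\medskip
\noindent{\bf Scope.} The neighbors of a vertex can be computed in time polynomial in $\log n$, so these networks need no stored wiring. The result is nevertheless of theoretical interest only. We have not optimized the constants, and the theorem improves on the factor $2$ only for $q>2^{216}$. For fixed $q$ our factor is close to $1$, but we do not prove that it tends to $1$.

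\section{Preliminaries}

\noindent{\bf Expansion and the Moore Bound.} A connected $(q+1)$-regular graph is \emph{Ramanujan} if all its eigenvalues other than $\pm(q+1)$ lie in $[-2\sqrt q,2\sqrt q]$. A $(q+1)$-regular graph of diameter $k$ has at most $\mu_{q+1,k}=1+(q+1)(1+q+\dots+q^{k-1})$ vertices.

\medskip
\noindent{\bf Quaternions.} Put $t=s+2$. Let $\A$ be the $\F_q[t]$-algebra generated by $\bi,\bj$, with $\bi^2=\nu$, $\bj^2=t-1$ and $\bi\bj=-\bj\bi$. Every element is a polynomial in $\bj$ with coefficients in the field $\F_q(\bi)$. Writing $\deg_\bj$ for its degree and $\Nrd$ for the reduced norm, we have
\begin{equation}\label{eq:aniso}
\deg\Nrd\gamma=\deg_\bj\gamma\qquad(0\ne\gamma\in\A).
\end{equation}
The assignment $\bi\mapsto\sm{0&\nu\\1&0}$, $\bj\mapsto\sqrt{1+s}\,\diag(1,-1)$ identifies $\A\otimes_{\F_q[t]}\F_q[[s]]$ with $M_2(\F_q[[s]])$. The matrices~\eqref{eq:gens} are the images of the set $\Sigma=\{1+(b+c\bi)\bj: b^2-\nu c^2=-1\}$, whose elements have norm $t$. We use two known facts.

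\begin{fact}[{\cite[Section 4]{Mor}}]\label{f:fact}
Every $\gamma\in\A$ with $\Nrd\gamma=t^k$ and $\gamma\equiv1\bmod\bj$ is uniquely of the form $t^l\gamma_1\cdots\gamma_{k-2l}$, where $\gamma_i\in\Sigma$ and no two consecutive factors are quaternion conjugates.
\end{fact}

\begin{fact}\label{f:ram}
The subgroup of $\mathrm{PGL}_2(R)$ generated by $\Sigma$ contains the image of $\mathrm{SL}_2(R)$, and its Cayley graph with respect to $\Sigma$ is Ramanujan.
\end{fact}

Fact~\ref{f:ram} is stated in~\cite{Mor} for irreducible moduli. It comes from strong approximation and Drinfeld's theorem~\cite{Drinfeld}, which apply to every modulus prime to $t(t-1)$; see~\cite{LSV,RSV,BGV}. The group $\mathrm{SL}_2(R)$ is transitive on $\mathbb P^1(R)$ and is generated by elements of odd order. Hence $G_{q,e}$ is connected, non-bipartite and Ramanujan.

\medskip
\noindent{\bf Counting walks.} Let $N_k(\xi_1,\xi_2)$ be the number of $\gamma$ as in Fact~\ref{f:fact} that map $\xi_1$ to $\xi_2$. This counts the non-backtracking walks of lengths $k,k-2,\dots$ between the two vertices. So the matrix $N_k$ is a sum of Geronimus polynomials in the adjacency matrix $A$ (cf.~\cite{DSS}), and equals $q^{k/2}U_k(A/2\sqrt q)$, where $U_k$ is the Chebyshev polynomial of the second kind. Its nontrivial eigenvalues are at most $(k+1)q^{k/2}$ in absolute value. If $\overline N_k$ denotes its average entry and $k\ge1$, then
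\begin{equation}\label{eq:var}
\overline N_k=\frac{1+q+\dots+q^k}{n}\ge q^{k-e},\qquad
\frac1{n^2}\sum_{\xi_1,\xi_2}\bigl|N_k(\xi_1,\xi_2)-\overline N_k\bigr|^2\le(k+1)^2q^{k-e}.
\end{equation}
For odd $m$ the element $\nu$ remains a non-square in $\F_{q^m}$, so all of the above holds with $q^m$ in place of $q$.

\medskip
\noindent{\bf Over the algebraic closure.} Let $\K=\overline{\F}_q$, of characteristic $p\ge3$, and $R_\K=\K[s]/(s^e)$. Over $\K$ we use the model $\bi=\diag(\sqrt\nu,-\sqrt\nu)$, $\bj=\sm{0&1\\t-1&0}$, which is conjugate over $\K[[s]]$ to the previous one. In it, $\A_\K$ consists of the matrices in $M_2(\K[t])$ that are upper triangular at $t=1$, the norm is the determinant, and
\[
\deg_\bj y=\max\{2\deg y_{11},\ 2\deg y_{22},\ 2\deg y_{12}+1,\ 2\deg y_{21}-1\}.
\]
A vector $u\in\K[t]^2$ is \emph{primitive} if its entries are coprime, and $\deg u$ is the larger of their degrees. We write $u^\perp$ for the row vector with $u^\perp v=\det(u,v)$. If $\tr M=0$, then $u^\perp M=-(Mu)^\perp$. We write $\partial=d/dt$, and $\ord$ for the order at $s=0$.

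\medskip
\noindent{\bf Cohomology.} Fix a prime $\ell\ne p$ and an isomorphism $\Ql\cong\mathbb C$. We use the trace formula and Deligne's theorem~\cite{Deligne} that $H^i_c$ of a variety has weights at most $i$. We also use the following two facts.

\begin{fact}[{Katz~\cite[Theorem 12]{Katz}}]\label{f:betti}
If $X\subset\mathbb A^N_\K$ is defined by $r$ equations of degree at most $2$, then $\sum_i\dim H^i_c(X,\Ql)\le3\cdot4^{N+r}$.
\end{fact}

\begin{fact}\label{f:lisse}
Let $\overline X\to U$ be a proper morphism to a smooth variety, with fibers of dimension at most $D$. Let $\iota:X\to\overline X$ be an open immersion and $\pi:X\to U$ the induced map. Suppose that $\iota_!\Ql$ is universally locally acyclic over $U$ outside a closed set $B$ whose fibers have dimension at most $b$. Then $R^i\pi_!\Ql$ is lisse for $i>D+b+1$.
\end{fact}

The second fact is the argument of the appendix to~\cite{Hooley}; see also~\cite[Section 2]{Sawin1}. After base change to a trait, the vanishing cycles are supported on $B$ and, shifted by $D$, are semiperverse~\cite[Corollary 4.6]{Illusie}. Their cohomology therefore vanishes in degrees above $D+b$. So all specialization maps are bijective in degrees above $D+b+1$.

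\section{Diameter vs.~Walk Counts}

Our main technical result turns the mean-square bound~\eqref{eq:var} into a bound for every pair.

\begin{theorem}\label{thm:count}
Let $k>e$ be even. For all vertices $\xi_1,\xi_2$ of $G_{q,e}$,
\[
\left|\frac{N_k(\xi_1,\xi_2)}{\overline N_k}-1\right|\le6\cdot64^k\,q^{\,4-(k-e)/18}.
\]
\end{theorem}

The Ramanujan bound alone gives such an estimate only for $k>2e$. We first deduce the bound on the diameter.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound holds because $\mu_{q+1,e-1}<n$. Let $L=\log_2q$. If $L\le216$, the bound $2\log_qn+2\log_q2+1\le2e+3$ of~\cite{LPS} suffices. Otherwise let $k$ be the least even integer for which $\Delta=k-e$ is at least $216e/L+145$. Then
\[
\frac{L\Delta}{18}-6\Delta\ge\frac{L\Delta}{36}\ge6e+4L+6 .
\]
So the error in Theorem~\ref{thm:count} is at most $6/64$, and every pair is joined by a walk of length at most $k$. The last assertion follows from $\mu_{q+1,k}\le2q^k$ and $n\ge q^e$.
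\end{proof}

From now on $k=2h$ and $\Delta=k-e\ge1$.

\subsection{The variety of walks}

Let $P$ be the variety over $\F_q$ whose points over an algebra $S$ are the rank-one direct summands of $(R\otimes S)^2$. It is smooth and geometrically connected of dimension $e$, and $P(\F_q)$ is our vertex set. We represent a point $\xi$ by a generating vector.

Call $\xi$ \emph{perfect} if, for every $1\le a\le e$, no nonzero $y\in\A_\K$ with $\deg_\bj y<a$ satisfies $\xi^\perp y\equiv0\bmod s^a$. This asks certain linear maps to be injective, so it defines an open subset $P^\circ\subset P$ over $\F_q$. We also put
\[
\Hg(\xi)=\{\phi\in\A_\K:\ \tr\phi=0,\ \deg_\bj\phi<2e,\ \phi\xi\equiv0\bmod s^e\}.
\]
The trace-zero elements of degree less than $2e$ map bijectively onto the trace-zero matrices over $R_\K$. So for each $b\in R_\K$ there is a unique $\phi\in\Hg(\xi)$ with $\phi\equiv b\,\xi\xi^\perp\bmod s^e$. The following elementary claim is proved in Appendix~\ref{app:perfect}.

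\begin{claim}\label{cl:perfect}
(a) For odd $m$, every point of $P(\F_{q^m})$ is perfect. Now let $\xi\in P^\circ(\K)$.

(b) For $0\le a\le e$, put $L_a=\{u\in\K[t]^2:\det(\xi,u)\equiv0\bmod s^a\}$. If the space $E$ of vectors in $L_a$ of degree at most $m$ is nonzero, then $a\le2m+1$ and $\dim E=2m+2-a$. If $\dim E\ge2J$, then $E\to L_a/s^JL_a$ is onto.

(c) $\Hg(\xi)$ contains no nonzero nilpotent matrix.
\end{claim}

Let $U=P^\circ\times P^\circ$. Let $\overline X$ be the scheme of pairs $\bigl((\xi_1,\xi_2),[\gamma:z]\bigr)$, where $(\xi_1,\xi_2)\in U$, $\gamma$ is a quaternion with $\deg_\bj\gamma\le k$, $z$ is a scalar, and
\begin{equation}\label{eq:X}
\Nrd\gamma=z^2t^k,\qquad\gamma\equiv z\bmod\bj,\qquad\det(\xi_2,\gamma\xi_1)\equiv0\bmod s^e .
\end{equation}
It is projective over $U$. Let $\iota:X\to\overline X$ be the inclusion of the open part $z\ne0$, and $\pi:X\to U$ the projection. By~\eqref{eq:aniso}, the fiber of $X$ over a pair of vertices has exactly $N_k(\xi_1,\xi_2)$ rational points. Let $B\subset\overline X_\K$ be the complement of the largest open set on which $\iota_!\Ql$ is universally locally acyclic over $U$. The following is proved in Section~\ref{sec:infinity}.

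\begin{theorem}\label{thm:geom}
The fibers of $\overline X\to U$ have dimension at most $\Delta+3$. The fibers of $B$ have dimension at most $\frac89\Delta+4$.
\end{theorem}

\subsection{Comparing the endpoints (proof of Theorem~\ref{thm:count})}

Put $w_0=\frac{17}9\Delta+8$. By Theorem~\ref{thm:geom} and Fact~\ref{f:lisse}, the sheaves $R^i\pi_!\Ql$ are lisse on $U$ for $i>w_0$. Let $T_m$ be the trace function on $U(\F_{q^m})$ of their alternating sum. We use the following claim, proved in Appendix~\ref{app:constant}.

\begin{claim}\label{cl:constant}
Let $U$ be a smooth, geometrically connected variety over $\F_q$. Let $T_m$ be the trace function of a signed sum of lisse mixed sheaves whose ranks add up to $r$. Suppose that there are constants $C$ and $c_m$ such that, for all odd $m$, the mean of $|T_m-c_m|^2$ over $U(\F_{q^m})$ is at most $Cq^{mw_0}$. Then there is a constant $c$ with $|T_1-c|\le r\,q^{w_0/2}$ at every point of $U(\F_q)$.
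\end{claim}

A fiber of $\pi$ lies in an affine space of dimension at most $2k$, cut out by the linear conditions in~\eqref{eq:X}. There it is defined by the $k$ coefficients of $(\Nrd\gamma-t^k)/(t-1)$. By Fact~\ref{f:betti}, its total Betti number is at most $\beta=3\cdot64^k$. By Deligne's theorem, its number of $\F_{q^m}$-points differs from $T_m$ by at most $(\beta-r)q^{mw_0/2}$, where $r$ is the total rank in degrees above $w_0$.

For odd $m$, Claim~\ref{cl:perfect}(a) shows that $U(\F_{q^m})$ is the set of all pairs of vertices of $G_{q^m,e}$. Since $w_0\ge\Delta$, inequality~\eqref{eq:var} for that graph gives the hypothesis of Claim~\ref{cl:constant}. Hence $|N_k(\xi_1,\xi_2)-c|\le\beta q^{w_0/2}$ for all pairs of vertices of $G_{q,e}$. Averaging gives the same bound for $|\overline N_k-c|$. Therefore
\[
|N_k(\xi_1,\xi_2)-\overline N_k|\le6\cdot64^k\,q^{17\Delta/18+4},
\]
and we divide by $\overline N_k\ge q^\Delta$. \qed

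\section{The Variety of Walks at Infinity}\label{sec:infinity}

We now prove Theorem~\ref{thm:geom}, working over $\K$. Fix $(\xi_1,\xi_2)\in U(\K)$. Lift each $\xi_i$ to $\K[[s]]^2$, and choose $\eta_i\in\K[[s]]^2$ with $\det(\xi_i,\eta_i)=1$.

A \emph{boundary point} is a point of the fiber of $\overline X$ with $z=0$. It is given by a nonzero matrix $x$ of determinant zero, so
\[
x=r\,u_2u_1^\perp,\qquad u_1,u_2\text{ primitive},\qquad\deg r+\deg u_1+\deg u_2\le h .
\]
Write $u_i=u_i^+\xi_i+u_i^-\eta_i$. The last condition in~\eqref{eq:X} says that $s^e$ divides $r\,u_1^-u_2^-$. Put
\[
\Theta=t^{-k}\,r^2\,u_1^+u_1^-u_2^+u_2^-\in\K[[s]].
\]
We call $x$ \emph{obstructed} if $u_1^+,u_2^+$ are units, $1\le\ord u_i^-<e$ for $i=1,2$, and there are $\phi_i\in\Hg(\xi_i)$ and a nonzero polynomial $\rho$ of degree less than $e$ such that
\begin{equation}\label{eq:obs}
\phi_1u_1=\rho u_1,\qquad\phi_2u_2=-\rho u_2,\qquad\rho\,\partial\Theta/\Theta\in s^{e-1}\K[[s]].
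\end{equation}

\begin{lemma}\label{lem:move}
A boundary point that is not obstructed does not lie in $B$.
\end{lemma}

\begin{lemma}\label{lem:rare}
The boundary points form a set of dimension at most $\Delta+2$. The obstructed ones lie in a closed set of dimension at most $\frac89\Delta+3$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
The fibers of $\overline X$ and of $B$ over $(\xi_1,\xi_2)$ are closed in a projective space. Intersecting with the hyperplane $z=0$ lowers their dimensions by at most one. So the lemmas give both bounds over closed points of $U$, and upper semicontinuity gives them over all points.
\end{proof}

\subsection{Moving the endpoints (proof of Lemma~\ref{lem:move})}

Let $x$ be a boundary point. Choose $\tau\in\K\setminus\{0,1,2\}$ with $r(\tau)\ne0$, so that $x(\tau)\ne0$, and put $\varpi=t-\tau$.

\medskip
\noindent{\bf Step 1: symmetries with poles.} A \emph{meromorphic solution} over a $\K$-algebra $S$ is a tuple $(\gamma,z,\xi_1',\xi_2')$, with $\gamma\in M_2(S[t,\varpi^{-1}])$, $z\in S$ and $\xi_i'\in P(S)$, such that
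\begin{itemize}
\item $\det\gamma=z^2t^k$ and $\det(\xi_2',\gamma\xi_1')\equiv0\bmod s^e$;
\item $\gamma(1)=\sm{z&*\\0&z}$;
\item $t^{-h}\gamma$ is regular at $\infty$, and its value there is lower triangular.
\end{itemize}
If $\gamma$ has no pole at $\tau$, these are exactly the conditions defining $\overline X$.

Let $\mathfrak g$ be the space of trace-zero matrices over $\K[\varpi^{-1}]$ that are strictly upper triangular at $t=1$ and lower triangular at $\infty$. Each entry has one normalization, so every trace-zero polar part at $\tau$ belongs to exactly one element of $\mathfrak g$. Let $\mathfrak w$ be the ideal of $\K[\varpi^{-1}]$ of functions vanishing at $t=0,1,2$, and let $\mathfrak L=\mathfrak g\oplus\mathfrak g\oplus\mathfrak w$.

Suppose that $(\sigma_1,\sigma_2,w)\in\mathfrak L\otimes S$ has nilpotent coefficients. Put $g_i=(1+\sigma_i/2)(1-\sigma_i/2)^{-1}$, which has determinant $1$, and let $\theta$ be the substitution $t\mapsto t+w$. Then
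\begin{equation}\label{eq:act}
\gamma\mapsto(1+w/t)^{-h}\,g_2\,\theta(\gamma)\,g_1^{-1},\qquad z\mapsto z,\qquad\xi_i'\mapsto g_i\,\theta(\xi_i')
\end{equation}
takes meromorphic solutions to meromorphic solutions. Indeed, the scalar factor restores the determinant, $\theta(s)$ is a unit multiple of $s$, and the conditions at $1$ and $\infty$ are preserved by the choice of $\mathfrak g$ and $\mathfrak w$. To first order the change is
\begin{equation}\label{eq:first}
\dot\gamma=w(\partial\gamma-h\gamma/t)+\sigma_2\gamma-\gamma\sigma_1,\qquad\dot\xi_i=\sigma_i\xi_i+w\,\partial\xi_i .
\end{equation}
We identify the tangent space $T$ of $U$ at $(\xi_1,\xi_2)$ with $R_\K^2$ through the two quantities $\det(\xi_i,\dot\xi_i)$. Let $\mathfrak L_x\subset\mathfrak L$ consist of the triples for which $\dot x$ has no pole at $\tau$.

\medskip
\noindent{\bf Step 2: if $\mathfrak L_x\to T$ is onto, then $x\notin B$.} Let $\widetilde X$ be the punctured affine cone over $\overline X$, and $\widetilde X_0$ its fiber over $(\xi_1,\xi_2)$. Let $O$ be the completed local ring of $\widetilde X_0$ at $(x,0)$, with tautological point $(\gamma,z)$. Let $\K[[y]]=\K[[y_1,\dots,y_{2e}]]$ be the completed local ring of $U$, and put $S=O[[y]]$ and $I=(y_1,\dots,y_{2e})$.

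Let $\mathcal E$ be the $O$-module of polar parts $\epsilon$ at $\tau$ for which $\tr(\mathrm{adj}(\gamma)\,\epsilon)$ has no pole. The polar part of $\dot\gamma$ lies in $\mathcal E$, since~\eqref{eq:act} preserves the determinant. As $\gamma(\tau)$ has a unit entry, left and right multiplication by $\mathrm{SL}_2(O[[\varpi]])$ brings $\gamma$ to the form $\diag(1,\delta)$. In this form $\mathcal E$ is given by $\epsilon_{22}=-\delta\epsilon_{11}$, so it is free and its formation commutes with reduction to $\K$. Moreover, for $\sigma_i=\sm{a_i&b_i\\c_i&-a_i}$,
\[
\sigma_2\gamma-\gamma\sigma_1=\begin{pmatrix}a_2-a_1&\delta b_2-b_1\\c_2-\delta c_1&-\delta(a_2-a_1)\end{pmatrix}.
\]
Hence $\mathfrak L\otimes O\to\mathcal E$ is onto. It splits, so its kernel reduces onto $\mathfrak L_x$. By our hypothesis and Nakayama's lemma,
\begin{equation}\label{eq:onto}
\mathfrak L\otimes O\longrightarrow\mathcal E\oplus(T\otimes O)\quad\text{is onto.}
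\end{equation}

Start with the solution $(\gamma,z,\xi_1,\xi_2)$ over $S$. Suppose that we have transformed it into a compatible system of meromorphic solutions modulo the powers of $I$. Suppose also that, modulo $I^l$, it has no pole and its endpoints are the tautological point of $U$ over $\K[[y]]$. This holds initially for $l=1$. Modulo $I^{l+1}$, the polar part lies in $\mathcal E\otimes_OI^l/I^{l+1}$, because the determinant has no pole. The error in the endpoints lies in $T\otimes I^l/I^{l+1}$. By~\eqref{eq:onto}, a transformation~\eqref{eq:act} with coefficients in $I^l$ removes both errors, and it changes nothing modulo $I^l$.

In the limit we obtain a homomorphism of $\K[[y]]$-algebras $\widehat{\mathcal O}_{\widetilde X,(x,0)}\to S$ that fixes $z$ and is an isomorphism modulo $I$. It is surjective by completeness, and injective because $S$ is flat over $\K[[y]]$. By Artin approximation~\cite[Corollary 2.6]{Artin}, $\widetilde X$ and $\widetilde X_0\times U$ have a common \'etale neighborhood of the point, compatibly with the maps to $U$ and with the function $z$. On it, $\iota_!\Ql$ is pulled back from $\widetilde X_0$, and so is universally locally acyclic over $U$~\cite[Th.~finitude, 2.16]{SGA}. Since $\widetilde X\to\overline X$ is smooth, $x\notin B$.

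\medskip
\noindent{\bf Step 3: if $\mathfrak L_x\to T$ is not onto, then $x$ is obstructed.} Let $\omega=dt/((t-1)s^e)$. The residue pairing on $R_\K$ is nondegenerate. So there are $b_1,b_2\in\K[[s]]$, not both zero modulo $s^e$, such that
\[
\Lambda=\Res_{s=0}\bigl(b_2\det(\xi_2,\dot\xi_2)-b_1\det(\xi_1,\dot\xi_1)\bigr)\omega
\]
vanishes on $\mathfrak L_x$. Take $\phi_i\in\Hg(\xi_i)$ with $\phi_i\equiv b_i\xi_i\xi_i^\perp$, so that $b_i\det(\xi_i,\sigma\xi_i)\equiv\tr(\phi_i\sigma)\bmod s^e$.

For $\sigma\in\mathfrak g$, the function $\tr(\phi_i\sigma)$ vanishes at $t=1$ and is $O(t^{e-1})$ at $\infty$. Hence $\tr(\phi_i\sigma)\omega$ has poles only at $s=0$ and at $\tau$. By the residue theorem,
\begin{equation}\label{eq:Lambda}
\Lambda=-\Res_\tau\bigl(\tr\phi_2\sigma_2-\tr\phi_1\sigma_1\bigr)\omega+\Res_{s=0}wF_0\,\omega,
\end{equation}
where $F_0=b_2\det(\xi_2,\partial\xi_2)-b_1\det(\xi_1,\partial\xi_1)$. The right side depends on $\sigma_1,\sigma_2$ only through their polar parts at $\tau$. It therefore vanishes for all $w\in\mathfrak w$ and all trace-zero matrices $\sigma_1,\sigma_2$ over $\K((\varpi))$ with $\dot x=0$. We use two families of such triples.

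First take $w=0$, and let $\sigma_1,\sigma_2$ be the trace-zero parts of $Zx$ and $xZ$, where $Z\in M_2(\K((\varpi)))$ is arbitrary. Then $\dot x=0$, and~\eqref{eq:Lambda} gives $\Res_\tau\tr((\phi_2x-x\phi_1)Z)\,\omega=0$. Thus $\phi_2x=x\phi_1$. It follows that $\phi_1$ preserves the kernel of $x$, so $\phi_1u_1=\rho u_1$ for a polynomial $\rho$. Then $u_1^\perp\phi_1=-\rho u_1^\perp$, which gives $\phi_2u_2=-\rho u_2$. We have $\det\phi_i=-\rho^2$, so $\deg\rho<e$. Also $\rho\ne0$, by Claim~\ref{cl:perfect}(c).

Put $\rho_1=\rho$ and $\rho_2=-\rho$. Reducing $\phi_iu_i=\rho_iu_i$ modulo $s^e$ gives
\begin{equation}\label{eq:cong}
\rho_iu_i^+\equiv b_iu_i^-,\qquad\rho_iu_i^-\equiv0\pmod{s^e}.
\end{equation}
Since $\rho\not\equiv0$, we conclude in turn that $u_i^-$ is not a unit, that $u_i^+$ is a unit, and that $u_i^-\not\equiv0\bmod s^e$.

Next choose trace-zero polynomial matrices $M_1,M_2,H$ with $M_iu_i=\partial u_i$ and $Hu_2=u_2$. They exist because the $u_i$ are primitive. Put $\kappa=\partial r/r-h/t$. For any $w\in\mathfrak w$, the choice
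\[
\sigma_1=-wM_1,\qquad\sigma_2=-w(M_2+\kappa H)
\]
gives $\dot x=0$ in~\eqref{eq:first}. Since $\tr(\phi_2H)=-2\rho$, equation~\eqref{eq:Lambda} becomes
\[
\Res_\tau wF\omega+\Res_{s=0}wF_0\,\omega=0,\qquad F=\tr\phi_2M_2-\tr\phi_1M_1-2\rho\kappa .
\]
Here $F$ is a rational function. By the Chinese remainder theorem, $w$ can approximate any element of $s\K[[s]]$ while vanishing to high order at the poles of $F\omega$ other than $\tau$ and $s=0$. For such $w$ the residue theorem gives $\Res_{s=0}w(F_0-F)\omega=0$. Hence $F-F_0\in s^{e-1}\K[[s]]$.

It remains to compute $F-F_0$. We claim that, for $i=1,2$,
\begin{equation}\label{eq:local}
\tr\phi_iM_i-b_i\det(\xi_i,\partial\xi_i)\equiv\rho_i\,\frac{\partial(u_i^+u_i^-)}{u_i^+u_i^-}\pmod{s^{e-1}}.
\end{equation}
To check this, drop the index $i$ and put $\nabla=\partial-M$. As $\tr M=0$ and $\det(\xi,\eta)=1$, we can write $\nabla\xi=c_1\xi+c_2\eta$ and $\nabla\eta=c_3\xi-c_1\eta$ with $c_1,c_2,c_3\in\K[[s]]$. The left side of~\eqref{eq:local} is congruent to $-bc_2$. The equation $\nabla u=0$ reads
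\[
\partial u^+=-c_1u^+-c_3u^-,\qquad\partial u^-=c_1u^--c_2u^+ .
\]
So the right side equals $-c_3\rho u^-/u^+-(c_2/u^-)\rho u^+$. The second equation shows that $c_2/u^-$ has at most a simple pole, and~\eqref{eq:local} now follows from~\eqref{eq:cong}.

Subtracting the two cases of~\eqref{eq:local} yields $F-F_0\equiv-\rho\,\partial\Theta/\Theta\bmod s^{e-1}$. This proves~\eqref{eq:obs}, and with Step 2 it proves the lemma. \qed

\subsection{Obstructed points are rare (proof of Lemma~\ref{lem:rare})}

Divide the boundary into finitely many pieces according to the values of
\[
m_i=\deg u_i,\qquad a_i=\min\{e,\ord u_i^-\},\qquad c=\ord r .
\]
These satisfy $a_1+a_2+c\ge e$ and $m_1+m_2\le h$. On a nonempty piece, Claim~\ref{cl:perfect}(b) shows that $u_1,u_2,r$ lie in linear spaces $E_1,E_2,E_3$ of dimensions
\[
d_1=2m_1+2-a_1,\qquad d_2=2m_2+2-a_2,\qquad d_3=h-m_1-m_2-c+1 .
\]
The sum of these is at most $2h+5-e=\Delta+5$. Rescaling $u_1$, $u_2$ or $r$ does not change the point, so the piece has dimension at most $\Delta+2$. This is the first assertion.

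Let $J=\lceil\Delta/6\rceil$. We split the obstructed points in a piece into two classes.

\medskip
\noindent{\bf Points with $\ord(\partial\Theta/\Theta)\le J-2$.} By~\eqref{eq:obs} we have $\ord\rho\ge e-J+1$. Since $\deg\rho<e$, the polynomial $\rho$ lies in a linear space of dimension at most $J-1$. The map $\det$ on $\Hg(\xi_i)$ is homogeneous and vanishes only at $0$, by Claim~\ref{cl:perfect}(c). It is therefore finite. So $\rho$ determines $\phi_1,\phi_2$ up to finitely many choices, and these determine $u_1,u_2$ up to scalars. The pairs $([u_1],[u_2])$ thus form a set of dimension at most $J-2$.

As $m_i\ge(a_i-1)/2$, the remaining factor $[r]$ has dimension
\[
d_3-1\le h+1-\tfrac12(a_1+a_2)-c\le\tfrac12\Delta+1 .
\]
So this class has dimension at most $\frac12\Delta+J-1\le\frac23\Delta$.

\medskip
\noindent{\bf Points with $\ord(\partial\Theta/\Theta)\ge J-1$.} If $d_1,d_2<2J$ and $d_3<J$, the whole piece has dimension at most $5J-6\le\frac56\Delta$. So assume otherwise.

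Write $\Theta=s^{a_1+a_2+2c}\,\Theta_1$, where $\Theta_1$ is a unit. As $\partial\Theta/\Theta$ has no pole, it equals $\partial\Theta_1/\Theta_1$. Hence $\partial\Theta_1\equiv0\bmod s^{J-1}$. So the coefficient of $s^l$ in $\Theta_1$ vanishes for every $1\le l\le J-1$ not divisible by $p$. There are at least $\frac23(J-1)$ such $l$. We show that these conditions are independent.

Suppose that $d_1\ge2J$, and fix $u_2$ and $r$. The class of $\Theta_1$ modulo $s^J$ depends only on the class of $u_1$ in $L_{a_1}/s^JL_{a_1}$. By Claim~\ref{cl:perfect}(b), the linear map from $E_1$ to this quotient is onto. Consider the open subset of the quotient on which $u_1^+$ is a unit and $\ord u_1^-=a_1$. The group $(\K[s]/s^J)^\times$ acts on it by multiplication, and an element $g$ multiplies $\Theta_1$ by $g^2$. Squaring is surjective on this group, since $p\ne2$. So the map from the open subset to $(\K[s]/s^J)^\times$ is onto, with fibers of equal dimension. The conditions on $\Theta_1$ therefore have codimension at least $\frac23(J-1)$ in $E_1$.

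The case $d_2\ge2J$ is the same. So is the case $d_3\ge J$, with the lattice $s^c\K[t]$ in place of $L_{a_1}$. This class therefore has dimension at most
\[
\Delta+2-\tfrac23(J-1)\le\tfrac89\Delta+3 .\qquad\qed
\]

\section{Conclusion and Open Questions}

We showed that optimal spectral expansion and nearly optimal diameter occur together in an explicit family of constant degree. Three questions remain. (1) {\bf Small degrees.} The term $216/\log_2q$ comes from the exponential bound on Betti numbers. Is the diameter of $G_{q,e}$ equal to $(1+o(1))e$ for every fixed $q$? (2) {\bf Irreducible moduli.} We used the modulus $s^e$ so that every vertex is perfect. For an irreducible modulus, the analogue of Claim~\ref{cl:perfect}(c) can fail, and we do not know how to treat the exceptional vertices. This case is the closer analogue of supersingular isogeny graphs. (3) {\bf Constant factors.} Our graphs approach the Moore Bound in the exponent only. Do graphs of fixed degree, Ramanujan or not, come within a constant factor of it as the diameter grows?

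\section*{Appendix}
\appendix

\section{Perfect Points}\label{app:perfect}

\begin{proof}[Proof of Claim~\ref{cl:perfect}]
(a) The condition on $y$ is linear and is defined over $\F_{q^m}$. If it had a nonzero solution, it would have one in $\A\otimes\F_{q^m}$. Such a $y$ has $s^a\mid\Nrd y$. But by~\eqref{eq:aniso} over $\F_{q^m}$, the polynomial $\Nrd y$ is nonzero of degree less than $a$, a contradiction.

(b) For $0\ne u\in L_a$, the matrix $(0\,|\,u)$ lies in $\A_\K$ and has $\deg_\bj\le2\deg u+1$. As $\xi$ is perfect, $a\le2\deg u+1$. The lattice $L_a$ has colength $a$ in $\K[t]^2$. So it has a reduced basis $v_1,v_2$, of degrees $n_1\le n_2$ with $n_1+n_2=a$, such that
\[
E=\{f_1v_1+f_2v_2:\deg f_i\le m-n_i\}.
\]
From $a\le2n_1+1$ we get $n_2\le n_1+1$. If $E\ne0$, then $m\ge n_1$, so the numbers $m-n_i+1$ are nonnegative. They differ by at most one, and their sum is $2m+2-a$. If the sum is at least $2J$, then both are at least $J$, which gives the surjectivity.

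(c) A nonzero nilpotent $\phi\in\Hg(\xi)$ has the form $c\,uu^\perp$, with $c\in\K[t]$ and $u=(f,g)^{\mathsf T}$ primitive. Its off-diagonal entries are $cf^2$ and $-cg^2$. Put
\[
\delta=\max\{2\deg f+1,\ 2\deg g\}=\deg_\bj(0\,|\,u).
\]
Then $2e>\deg_\bj\phi\ge2\deg c+2\delta-1$, so $\deg c+\delta\le e$. The condition $\phi\xi\equiv0$ says that $s^e\mid c\det(u,\xi)$. Since $\phi\in\A_\K$, we have $c(1)=0$ or $g(1)=0$.

If $c(1)=0$, then $\ord c\le\deg c-1\le e-\delta-1$. So $s^{\delta+1}\mid\det(u,\xi)$, and the matrix $(0\,|\,u)$ contradicts perfection with $a=\delta+1\le e$.

If $g(1)=0$, then $(u\,|\,0)$ lies in $\A_\K$ and has $\deg_\bj=\delta-1$, while $s^\delta\mid\det(u,\xi)$. This contradicts perfection with $a=\delta$.
\end{proof}

\section{From Mean Square to Every Point}\label{app:constant}

\begin{proof}[Proof of Claim~\ref{cl:constant}]
Replace the sheaves by their irreducible constituents on $U$, which are pure~\cite{Deligne}. A constituent that is not geometrically irreducible is induced from an extension of $\F_q$ of some degree $d'>1$. Its trace function vanishes over $\F_{q^m}$ unless $d'\mid m$. Let $M$ be an even common multiple of these degrees, and consider only $m\equiv1\bmod M$.

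Every other constituent is a twist, by a character $\alpha^{\deg}$, of a member of a finite list of sheaves $\mathcal V$. We take these to be geometrically irreducible, pairwise geometrically non-isomorphic, and pure of weight $0$, and we include the constant sheaf. Writing $T_{\mathcal V}$ for their trace functions,
\[
T_m=\sum_{\mathcal V}c_{\mathcal V}(m)\,T_{\mathcal V},\qquad c_{\mathcal V}(m)=\sum_\alpha\pm\alpha^m,
\]
with one term $\pm\alpha^m$ for each constituent.

By Deligne's theorem, the Gram matrix of the functions $T_{\mathcal V}$ for the uniform measure on $U(\F_{q^m})$ tends to the identity as $m\to\infty$. The hypothesis therefore gives $c_{\mathcal V}(m)=O(q^{mw_0/2})$ for every nonconstant $\mathcal V$. Write
\[
c_{\mathcal V}(1+Ml)=\sum_\alpha\pm\alpha\,(\alpha^M)^l,
\]
and group the terms by the value of $\alpha^M$. The growth bound forces $\sum\pm\alpha=0$ within every group with $|\alpha|>q^{w_0/2}$. So only terms with $|\alpha|\le q^{w_0/2}$ contribute to $c_{\mathcal V}(1)$. Since $|T_{\mathcal V}|\le\operatorname{rank}\mathcal V$, the nonconstant sheaves contribute at most $r\,q^{w_0/2}$ to $T_1$ at each point. Take $c$ to be the coefficient of the constant sheaf.
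\end{proof}

\end{document}
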